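\documentclass[12pt, a4paper]{amsart}

\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ex}[thm]{Example}

\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\MT}{\operatorname{MT}}
\newcommand\OO{{\mathcal{O}}}
\newcommand\F{{\mathcal{F}}}
\newcommand\pp{{\mathbb{P}}}
\newcommand\Z{{\mathbb{Z}}}
\newcommand\Q{{\mathbb{Q}}}
\newcommand\C{{\mathbb{C}}}
\newcommand\ox{{\omega_X}}

\numberwithin{equation}{section}

\title[Euler characteristic and irregularity]
{A linear bound for the irregularity in terms of the Euler characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth model of a subvariety of positive dimension and of
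codimension at least $2$ in a simple abelian variety of dimension $g$. We
show that $\chi(\ox)\ge g/2$. Schoen surfaces attain equality. We also show
that $q(X)\le 2\chi(\ox)$ for every variety without irregular fibrations such
that $q(X)\ge\dim X+2$, provided that its Albanese variety is not isogenous to
a power of an elliptic curve or of a quaternionic abelian surface.
\end{abstract}
\maketitle

\section{Introduction}

This paper is concerned with the following question: how small can the
holomorphic Euler characteristic of a smooth model of a subvariety of an
abelian variety be?

Let $X$ be a smooth projective variety of maximal Albanese dimension. Green
and Lazarsfeld \cite{GL1} showed that $\chi(\ox)\ge0$. An {\em irregular
fibration} of $X$ is a surjective morphism $X\to Y$ with connected fibers onto
a normal variety, with $0<\dim Y<\dim X$, such that a smooth model of $Y$ has
maximal Albanese dimension. Pareschi and Popa \cite{PP} extended the
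Castelnuovo--de Franchis inequality for surfaces as follows:

{\it If $X$ has no irregular fibrations, then $\chi(\ox)\ge q(X)-\dim X$.}

This bound depends only on the codimension of the Albanese image. In
codimension $1$ it cannot be improved, because theta divisors have $\chi=1$.
In codimension $2$ it says that $\chi(\ox)\ge 2$, however large $q(X)$ may be.
Lazarsfeld and Popa \cite[\S3]{LP} conjectured that the inequality is strict
when $\chi(\ox)\ge2$ and $q(X)$ is very large compared with $\chi(\ox)$. Their
reason is that $X$ determines a vector bundle of rank $\chi(\ox)$ on
$\pp^{q(X)-1}$, which does not split when $q(X)\ge\dim X+2$, and non-split
bundles of small rank are not expected to exist. The same reasoning predicts
that in any codimension $\ge 2$ the irregularity is bounded by a function of
$\chi(\ox)$ alone. However, the splitting problem is open even in rank $2$.

Here we prove a linear bound of this kind, in all dimensions and with no
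restriction on the singularities of the image. Let us call an abelian variety
{\em exceptional} if it is isogenous to a power of an elliptic curve, or to a
power of a simple abelian surface whose endomorphism algebra is a quaternion
algebra over $\Q$.
\medskip

\noindent{\bf Theorem.}
{\em Let $X$ be a smooth projective variety of dimension $n\ge1$, and let
$a\colon X\to A$ be a morphism, generically finite onto its image, to an
abelian variety of dimension $g\ge n+2$. Assume that one of the following
holds:
\begin{itemize}
\item[i)] $A$ is simple;
\item[ii)] $a$ is the Albanese map, $X$ has no irregular fibrations and $A$
is not exceptional.
\end{itemize}
Then $\chi(\ox)\ge g/2$. If $A$ is simple and $g$ is prime, then
$\chi(\ox)\ge g-1$.}
\medskip

Both inequalities are attained: the first by the surfaces of Schoen \cite{Sc},
for which $g=4$, and the second by subvarieties of Jacobians (see Section
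\ref{Sexamples}). In case ii) the conclusion reads $q(X)\le2\chi(\ox)$. For
non-exceptional Albanese varieties this contains the conjecture of Lazarsfeld
and Popa, which concerns only the boundary case $\chi(\ox)=q(X)-\dim X$. Our
method gives no information when the Albanese variety is exceptional, and we
do not settle that case. It does apply in codimension $0$ and $1$, where it
determines the numbers $h^j(\OO_X)$ as soon as $\chi(\ox)<g/2$ (Theorem
\ref{mainT}).

We work with the bundle of \cite{LP}. It is obtained by assembling the
derivative complexes of \cite{GL1}, \cite{GL2} into a complex of bundles on a
projective space, a device that goes back to \cite{EL} and \cite{HP}. The new
point is that this bundle has symmetries even when $X$ has none: a subtorus of
the Mumford--Tate group of $X$ acts on it. Galois conjugation of the Hodge
decomposition provides a one-parameter subgroup with a large fixed linear
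space. If the rank is small, this forces the Chern roots of the bundle to be
integers, which is incompatible with its resolution. Splitting theorems for
torus-equivariant bundles on projective space were proved by Klyachko
\cite{Kl}, Ilten and S\"u\ss\ \cite{IS} and Stapleton \cite{St}. They require
a large torus or a very small rank. We need only a statement on Chern classes,
and for this a single $\C^*$ suffices.
\medskip

\noindent{\bf Notation and conventions.}
Varieties are complex, irreducible and projective. For $X$ smooth we write
$q(X)=h^1(\OO_X)$ and we identify $H^j(\OO_X)$ with $H^{0,j}(X)$. For an
abelian variety $A$ we set $\End^0(A)=\End(A)\otimes\Q$. The space of lines in
a vector space $V$ is denoted by $\pp(V)$. A {\em cocharacter} of a complex
algebraic group $G$ is an algebraic homomorphism $\C^*\to G$; cocharacters of
a torus are written additively.

If $\F$ is a vector bundle of rank $r\le N$ on $\pp^N$, we regard its Chern
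classes as integers $c_i$. The {\em Chern roots} of $\F$ are the $r$ complex
roots of the polynomial $z^r-c_1z^{r-1}+\dots+(-1)^rc_r$.

\section{Preliminaries}\label{pre}

We collect what we need from generic vanishing theory and from the theory of
Mumford--Tate groups. Throughout, $X$ is a smooth variety of dimension
$n\ge1$, $A$ is an abelian variety of dimension $g$, and $a\colon X\to A$ is
generically finite onto its image. We set
$$V:=H^1(A,\OO_A),\qquad
V^i(a):=\{P\in\Pic^0(A)\ |\ H^i(X,\ox\otimes a^*P)\ne0\}.$$
For $v\in V$, we denote by $P_v\in\Pic^0(A)$ the image of $v$ under the
exponential map. The {\em derivative complex} $D_v$ is the complex
$$0\to H^0(\OO_X)\to H^1(\OO_X)\to\dots\to H^n(\OO_X)\to0$$
whose differential is cup product with $a^*v$.

\begin{thm}[Green--Lazarsfeld]\label{GVT}
In the above situation:
\begin{itemize}
\item[a)] every irreducible component of $V^i(a)$ is a translate of an abelian
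subvariety of $\Pic^0(A)$ of codimension $\ge i$;
\item[b)] if $a$ is the Albanese map and $\dim V^i(a)>0$ for some $i>0$, then
$X$ has an irregular fibration;
\item[c)] for $v\in V$ and for all sufficiently small $t\ne0$, one has
$h^j(X,a^*P_{tv})=\dim H^j(D_v)$ for every $j$.
\end{itemize}
\end{thm}
\begin{proof}
See \cite{GL1} and \cite[Thm. 0.1 and \S3]{GL2}. For morphisms other than the
Albanese map, see also \cite[Rem. 1.6]{EL}.
\end{proof}

We consider the following condition on $a$:
\begin{itemize}
\item[$(*)$] some punctured neighborhood of the origin of $\Pic^0(A)$ is
disjoint from $V^i(a)$ for every $i>0$.
\end{itemize}

\begin{cor}\label{isolated}
Condition $(*)$ holds if $A$ is simple. It also holds if $a$ is the Albanese
map and $X$ has no irregular fibrations.
\end{cor}
\begin{proof}
In both cases $V^i(a)$ is finite for $i>0$, by Theorem \ref{GVT}, a) and b)
respectively.
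\end{proof}

Put $\pp:=\pp(V)\cong\pp^{g-1}$. The inclusion
$\OO_\pp(-1)\subset V\otimes\OO_\pp$ and the cup product define a complex
\begin{equation}\label{BGG}
0\to H^0(\OO_X)\otimes\OO_\pp(-n)\to\dots\to
H^n(\OO_X)\otimes\OO_\pp\to\F\to0,
\end{equation}
in which $H^j(\OO_X)$ is tensored with $\OO_\pp(j-n)$, and $\F$ is defined as
a cokernel. The sheaf $\F$ is the {\em BGG sheaf} of \cite{LP}, and the next
statement is taken from there.

\begin{prop}\label{bundle}
Assume $(*)$. Then \eqref{BGG} is exact and $\F$ is a globally generated
vector bundle of rank $\chi(\ox)$. Moreover,
$a^*\colon H^1(A,\Q)\to H^1(X,\Q)$ is injective.
\end{prop}
\begin{proof}
Let $0\ne v\in V$. By $(*)$ and Serre duality, $H^j(X,a^*P_{tv})=0$ for $j<n$
and small $t\ne0$. By Theorem \ref{GVT}, c), we get $H^j(D_v)=0$ for $j<n$.
The complex $D_v$ is the fiber at $[v]$ of the complex of bundles preceding
$\F$ in \eqref{BGG}. Hence the differentials have constant rank, \eqref{BGG}
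is exact, and $\F$ is locally free of rank
$\sum_j(-1)^{n-j}h^j(\OO_X)=\chi(\ox)$. It is a quotient of a trivial bundle.

Finally, $H^0(D_v)=0$ means that $a^*v\ne0$. So $a^*$ is injective on
$H^{0,1}(A)$, and by conjugation on $H^1(A,\C)$.
\end{proof}

Now let $W$ be a finite direct sum of polarizable rational Hodge structures.
Let $\mu_W$ and $\bar\mu_W$ be the cocharacters of $GL(W_\C)$ that act on
$W^{p,q}$ with weights $p$ and $q$ respectively. The {\em Mumford--Tate group}
$\MT(W)$ is the smallest algebraic subgroup of $GL(W)$ defined over $\Q$ whose
complexification contains the image of $\mu_W$. The following facts are
standard (see \cite[Ch. I]{GGK}).

\begin{thm}\label{MT}
In the above situation:
\begin{itemize}
\item[a)] $\MT(W)$ is connected and reductive, and $\MT(W)_\C$ is generated by
the images of the conjugates $\sigma\mu_W$, $\sigma\in\Aut(\C)$, one of which
is $\bar\mu_W$;
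\item[b)] every morphism of Hodge structures $W\otimes W\to W$ is equivariant
for $\MT(W)$, and an element of $\End(W)$ is a morphism of Hodge structures if
and only if it commutes with $\MT(W)$;
\item[c)] every Hodge substructure $W'\subset W$ is stable under $\MT(W)$, and
restriction gives a surjection $\MT(W)\to\MT(W')$.
\end{itemize}
\end{thm}

For the abelian variety $A$ we write
$$H:=H^1(A,\Q),\qquad G:=\MT(H)_\C,\qquad \mu:=\mu_H,\qquad
\bar\mu:=\bar\mu_H.$$
Thus $H_\C=V\oplus\bar V$, the cocharacter $\mu$ has weight $0$ on $V$ and
weight $1$ on $\bar V$, and $\mu+\bar\mu$ is the cocharacter of homotheties.
A polarization gives an inclusion $G\subset GSp(H_\C)$, so $G$ has rank at
most $g+1$.

\begin{thm}[Tankeev \cite{Ta}, Ribet \cite{Ri}]\label{prime}
If $A$ is simple and $g\ge3$ is prime, then $G$ has rank $g+1$.
\end{thm}

More precisely, these authors show that the Hodge group
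$(G\cap Sp(H_\C))^0$ is the connected centralizer of $\End^0(A)$ in
$Sp(H_\C)$. According to the type of $\End^0(A)$, this centralizer is
$Sp_{2g}$, $(SL_2)^g$, $GL_g$ or $(\C^*)^g$. Each of these has rank $g$, and
$G$ also contains the homotheties.

\section{The theorem}

A cocharacter of $G$ that commutes with $\mu$ preserves $V$. We call it
{\em admissible} if it does not act on $V$ by scalars. We denote by $m(A)$ the
largest dimension of a weight space in $V$ of an admissible cocharacter, and
we set $m(A)=0$ if there is none. Note that $m(A)\le g-1$.

We will deduce the Theorem of the Introduction from the following statement.

\begin{thm}\label{mainT}
Let $X$ be a smooth variety of dimension $n\ge1$ and let $A$ be an abelian
variety of dimension $g$. Let $a\colon X\to A$ be a morphism which is
generically finite onto its image and satisfies $(*)$. If $\chi(\ox)<m(A)$,
then:
\begin{itemize}
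\item[a)] $g\le n+1$;
\item[b)] if $g=n+1$, or if $g=n=q(X)$, then $h^j(\OO_X)=\binom gj$ for every
$j<n$.
\end{itemize}
\end{thm}

We begin by estimating $m(A)$. Next we show that admissible cocharacters act
on the BGG bundle, and we determine what such an action implies for the Chern
roots.

\begin{lem}\label{half}
If $A$ is not exceptional, then $m(A)\ge g/2$. If $g\ge2$ and $G$ has rank
$g+1$, then $m(A)=g-1$.
\end{lem}
\begin{proof}
Fix a maximal torus $T\subset G$ containing the image of $\mu$. It contains
the homotheties, hence also the image of $\bar\mu$.

If $G$ has rank $g+1$, then $T$ is a maximal torus of $GSp(H_\C)$ preserving
the Lagrangian subspaces $V$ and $\bar V$. It therefore acts on $V$ through
the group of all diagonal matrices in a suitable basis. Some cocharacter of
$T$ has weights $(w,0,\dots,0)$ on $V$ with $w\ne0$, and the second statement
follows.

We turn to the first statement. Call a cocharacter of $G$ {\em balanced} if
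its weights on $H_\C$ are $0$ and $1$, each with multiplicity $g$. The
conjugates of $\mu$ under $\Aut(\C)$ and under $G$ are balanced. Let $\nu$ be
a balanced cocharacter commuting with $\mu$. If $\nu$ is scalar on $V$, then
$V$ and $\bar V$ are its two weight spaces, so $\nu=\mu$ or $\nu=\bar\mu$.
Otherwise $\nu$ is admissible and has exactly two weight spaces in $V$, so
that $m(A)\ge g/2$. We may therefore assume:
\begin{itemize}
\item[$(\dagger)$] $\mu$ and $\bar\mu$ are the only balanced cocharacters that
commute with $\mu$.
\end{itemize}
We have to show that $A$ is exceptional.
\smallskip

{\em Case 1: $\mu$ is central in $G$.} The center of $G$ is defined over $\Q$,
so all the conjugates $\sigma\mu$ are central. By $(\dagger)$ and Theorem
\ref{MT}, a), the group $G$ is generated by the images of $\mu$ and $\bar\mu$.
By Theorem \ref{MT}, b),
$$\End^0(A)\otimes\C\cong\End(V)\times\End(\bar V)\cong M_g(\C)\times M_g(\C).$$
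Complex conjugation exchanges the two factors. So $\End^0(A)$ is a central
simple algebra of dimension $g^2$ over an imaginary quadratic field.
\smallskip

{\em Case 2: $\mu$ is not central in $G$.} The Lie algebra of $G$ lies in
$\End(H_\C)$, hence $\langle\beta,\mu\rangle\in\{0,\pm1\}$ for every root
$\beta$ of $(G,T)$. By assumption there is a root $\alpha$ with
$\langle\alpha,\mu\rangle=1$. The corresponding reflection sends $\mu$ to
$\mu-\alpha^\vee$, which is a balanced cocharacter of $T$ different from
$\mu$. By $(\dagger)$ it is $\bar\mu$, that is,
\begin{equation}\label{coroot}
\alpha^\vee=\mu-\bar\mu .
\end{equation}
In particular, $\alpha$ is the only root with $\langle\alpha,\mu\rangle=1$.
Since $\mu+\bar\mu$ is central, \eqref{coroot} gives
$\langle\beta,\alpha^\vee\rangle=2\langle\beta,\mu\rangle=0$ for every root
$\beta\ne\pm\alpha$. Hence the almost simple factor $G_1$ of $G$ to which
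$\alpha$ belongs has rank $1$. By \eqref{coroot} the weights of $\alpha^\vee$
on $H_\C$ are $\pm1$. So $G_1\cong SL_2$, and $H_\C$ is the sum of $g$ copies
of its standard representation. Moreover $2\mu=\alpha^\vee+(\mu+\bar\mu)$,
hence the image of $\mu$ lies in $\C^*\cdot G_1$.

Let $\sigma\in\Aut(\C)$. The image of $\sigma\mu$ lies in
$\C^*\cdot\sigma G_1$, and $\sigma G_1$ is an almost simple factor of $G$.
Suppose that $\sigma G_1\ne G_1$. Then $\sigma\mu$ centralizes $G_1$, and so
it commutes with $\mu$. This contradicts $(\dagger)$, because neither $\mu$
nor $\bar\mu$ centralizes $G_1$. Therefore $\sigma G_1=G_1$ for all $\sigma$,
and Theorem \ref{MT} gives $G=\C^*\cdot G_1$ and
$\End^0(A)\otimes\C\cong M_g(\C)$. So $\End^0(A)$ is a central simple algebra
of dimension $g^2$ over $\Q$.
\smallskip

In both cases $\End^0(A)$ is simple, of dimension $g^2$ over its center $K$.
Hence $A$ is isogenous to $B^s$ with $B$ simple, and $\End^0(A)=M_s(D)$, where
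$D=\End^0(B)$ is a division algebra. Write $\dim_KD=\delta^2$. Then
$s\delta=g$, so $\dim B=\delta$. Since $H^1(B,\Q)$ is a nonzero vector space
over $D$, we have
$$2\delta\ge[K:\Q]\,\delta^2 .$$
So either $\delta=1$ and $B$ is an elliptic curve, or $\delta=2$, $K=\Q$ and
$D$ is a quaternion algebra. Thus $A$ is exceptional.
\end{proof}

\begin{lem}\label{equiv}
Assume $(*)$, and let $\nu$ be a cocharacter of $G$ commuting with $\mu$. Then
there is an integer $N>0$ such that the BGG bundle $\F$ is equivariant for the
action of $\C^*$ on $\pp(V)$ given by $t\mapsto\nu(t)^N$.
\end{lem}
\begin{proof}
Let $W=H^*(X,\Q)$ and $\tilde G=\MT(W)_\C$. By Theorem \ref{MT}, b), the group
$\tilde G$ acts on $H^*(X,\C)$ by ring automorphisms. By Proposition
\ref{bundle}, $a^*$ identifies $H$ with a Hodge substructure of $W$, so we
have a surjection $\tilde G\to G$.

Let $\tilde S\subset\tilde G$ be the torus generated by the images of $\mu_W$
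and $\bar\mu_W$. Its image $S\subset G$ is generated by the image of $\mu$ and
the homotheties, so $\nu$ takes values in the centralizer $Z_G(S)$. The map
$Z_{\tilde G}(\tilde S)\to Z_G(S)$ is a surjection of connected groups, and
every maximal torus of the target is the image of a maximal torus of the
source (\cite[11.12, 11.14]{Bo}). It follows that for some $N>0$ the
cocharacter $t\mapsto\nu(t)^N$ lifts to a cocharacter $\tilde\nu$ of
$Z_{\tilde G}(\tilde S)$.

The spaces $H^{p,q}(X)$ are the weight spaces of $\tilde S$, so they are
preserved by $\tilde\nu$. Thus $\C^*$ acts on each $H^j(\OO_X)$, and
$$\tilde\nu(t)(a^*v\cup x)=a^*(\nu(t)^Nv)\cup\tilde\nu(t)x$$
for $v\in V$ and $x\in H^j(\OO_X)$. Give $\OO_\pp(-1)\subset V\otimes\OO_\pp$
the induced linearization. Then the differentials in \eqref{BGG} are
equivariant, and so is the cokernel $\F$.
\end{proof}

\begin{prop}\label{roots}
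Let $\C^*$ act linearly, and not by scalars, on a vector space $V$. Assume
that some weight space has dimension $m$. If $\F$ is an equivariant vector
bundle of rank $r<m$ on $\pp(V)$, then the Chern roots of $\F$ are integers.
\end{prop}
\begin{proof}
Twisting $V$ by a character does not change the action on $\pp(V)$. So we may
assume that the given weight space $V_0$ has weight $0$. Write
$H^*_{\C^*}(\mathrm{pt},\Z)=\Z[u]$, where the representation $\C_b$ of weight
$b$ has first Chern class $bu$. Let $h$ be the equivariant first Chern class
of $\OO(1)$. The ring $H^*_{\C^*}(\pp(V),\Z)$ is a free $\Z[u]$-module with
basis $1,h,\dots,h^{\dim V-1}$. Hence for $i\le r$ the equivariant Chern class
$c_i^{\C^*}(\F)$ is, in a unique way, a homogeneous polynomial of degree $i$
in $h$ and $u$. Set
$$\Phi(z,h,u):=\sum_{i=0}^r(-1)^ic_i^{\C^*}(\F)\,z^{r-i}\in\Z[z,h,u].$$
This polynomial is homogeneous of degree $r$ and monic in $z$. The Chern roots
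of $\F$ are the roots of $\Phi(z,1,0)$.

We first restrict to $\pp(V_0)$. The action is trivial there, so
$$H^*_{\C^*}(\pp(V_0),\Z)=\Z[h,u]/(h^m),\qquad
\F|_{\pp(V_0)}=\bigoplus_{b\in\Z}\F_b\otimes\C_b ,$$
where the $\F_b$ are vector bundles with trivial action. Let $r_b$ be the rank
of $\F_b$ and let
$$\Phi_b(z,h):=\sum_{i=0}^{r_b}(-1)^ic_i(\F_b)\,h^iz^{r_b-i}.$$
The Whitney formula gives
$$\Phi(z,h,u)\equiv\prod_b\Phi_b(z-bu,h)\pmod{h^m}.$$
Both sides are homogeneous of degree $r<m$, so they are equal as polynomials.
Each $\Phi_b$ is a binary form, monic in $z$, and hence splits into linear
factors over $\C$. We obtain
\begin{equation}\label{factor}
\Phi(z,h,u)=\prod_{i=1}^r(z-d_ih-b_iu),\qquad d_i\in\C,\quad b_i\in\Z .
\end{equation}
The $d_i$ are the Chern roots of $\F$.

Since the action is not scalar, $V$ contains an eigenvector $v$ of weight
$w\ne0$. Restriction to the fixed point $[v]$ sends $h$ to $-wu$. Therefore
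$$\Phi(z,-wu,u)=\prod_{i=1}^r(z-e_iu),$$
where $e_1,\dots,e_r\in\Z$ are the weights of the fiber of $\F$ at $[v]$.
Comparing with \eqref{factor}, we see that $b_i-wd_i\in\Z$ for every $i$. So
the $d_i$ are rational. They are roots of a monic polynomial with integer
coefficients, hence they are integers.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainT}]
Write $r=\chi(\ox)$ and $h^j=h^j(\OO_X)$. By Proposition \ref{bundle}, the BGG
bundle $\F$ has rank $r$. Since $0\le r<m(A)\le g-1$, we have $g\ge2$. Choose
an admissible cocharacter with a weight space of dimension $m(A)$ in $V$. Its
positive multiples have the same weight spaces. By Lemma \ref{equiv} and
Proposition \ref{roots}, the Chern roots $d_1,\dots,d_r$ of $\F$ are integers.

Since $\F$ is globally generated, its Chern classes $c_i$ are nonnegative. So
the polynomial $z^r-c_1z^{r-1}+\dots+(-1)^rc_r$ has no negative root, and
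$d_i\ge0$ for every $i$.

The bundles $\F$ and $\bigoplus_i\OO_\pp(d_i)$ have the same rank and the same
Chern classes. Hence they have the same class in the Grothendieck ring
$K(\pp)=\Z[y]/(1-y)^g$, where $y=[\OO_\pp(-1)]$. By \eqref{BGG},
\begin{equation}\label{Kclass}
\sum_{s=0}^n(-1)^sh^{n-s}y^s=\sum_{i=1}^ry^{-d_i}\quad\text{in }K(\pp).
\end{equation}
Multiplying by $y$ and taking Euler characteristics, we get
\begin{equation}\label{euler}
\sum_{s=0}^n(-1)^sh^{n-s}\chi(\OO_\pp(-s-1))=\sum_{i=1}^r\chi(\OO_\pp(d_i-1)).
\end{equation}
The $i$-th term on the right is $0$ if $d_i=0$, is $1$ if $d_i=1$, and is at
least $g$ if $d_i\ge2$. To compute the left side, recall that
$\chi(\OO_\pp(-t))=0$ for $1\le t\le g-1$, while
$\chi(\OO_\pp(-g))=(-1)^{g-1}$ and $\chi(\OO_\pp(-g-1))=(-1)^{g-1}g$.

Suppose that $g\ge n+2$. Then the left side of \eqref{euler} vanishes, so all
the $d_i$ are $0$. By \eqref{Kclass}, the polynomial
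$$R(y):=\sum_{s=0}^n(-1)^sh^{n-s}y^s-r$$
is divisible by $(1-y)^g$. But $h^0=1$ and $n\ge1$, so $R$ has degree exactly
$n$, and $n<g$. This contradiction proves a).

Suppose that $g=n+1$. Then the left side of \eqref{euler} equals $1$. So one
of the $d_i$ is $1$ and the others are $0$. Multiplying \eqref{Kclass} by $y$,
we find that
$$1+(r-1)y-\sum_{s=0}^n(-1)^sh^{n-s}y^{s+1}$$
is divisible by $(1-y)^g$. This polynomial has degree $g$ and constant term
$1$, so it equals $(1-y)^g$. Hence $h^{n-s}=\binom g{s+1}=\binom g{n-s}$ for
$s\ge1$.

Finally, suppose that $g=n=q(X)$. Then the left side of \eqref{euler} equals
$h^1-g=0$, so again all the $d_i$ are $0$ and $(1-y)^g$ divides $R$. Now $R$
has degree $g$ and leading coefficient $(-1)^g$, so $R=(1-y)^g$. Hence
$h^{n-s}=\binom gs=\binom g{n-s}$ for $s\ge1$. This proves b).
\end{proof}

\begin{proof}[Proof of the Theorem of the Introduction]
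In both cases i) and ii), condition $(*)$ holds by Corollary \ref{isolated}.
Since $g\ge n+2$, Theorem \ref{mainT}, a) gives $\chi(\ox)\ge m(A)$. We have
$g\ge3$, and a simple abelian variety of dimension $\ge3$ is not exceptional.
So in both cases $m(A)\ge g/2$ by Lemma \ref{half}. If $A$ is simple and $g$
is prime, then $m(A)=g-1$ by Theorem \ref{prime} and Lemma \ref{half}.
\end{proof}

\noindent{\bf Remark:} The same proof gives $\chi(\ox)\ge g-1$ whenever $(*)$
holds, $g\ge n+2$ and the Mumford--Tate group of $A$ has rank $g+1$. At the
other extreme, if $A$ is exceptional then the centralizer of $\mu$ in $G$ acts
on $V$ by scalars. In that case $m(A)=0$ and Theorem \ref{mainT} is empty.

\section{Examples}\label{Sexamples}

The first two examples attain the bounds of the Theorem. The third shows that
the assumptions on the codimension and on the fibrations are both needed.

\begin{ex}
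{\rm Schoen \cite{Sc} constructed a $4$-dimensional family of surfaces of
general type with $q=4$ and $p_g=5$; see also \cite{CMR}. A very general member
$X$ of this family lies in a simple abelian fourfold $A$. Here $n=2$, $g=4$
and $\chi(\ox)=2=g/2$. So the inequality $g\le2\chi(\ox)$ does not hold with
any smaller constant in place of $2$, and the bound $\chi(\ox)\ge g-1$ does
not extend to all simple abelian varieties. We do not know whether $g/2$ is
the right bound for large composite $g$.}
\end{ex}

\begin{ex}
{\rm Let $C$ be a very general curve of genus $g\ge3$. Its Jacobian $A$ is
simple, with Mumford--Tate group $GSp_{2g}$, so $m(A)=g-1$. For
$1\le n\le g-2$, let $X$ be the $n$-th symmetric product of $C$ and let
$a\colon X\to A$ be the Abel--Jacobi map. One has $h^j(\OO_X)=\binom gj$ for
$j\le n$, and therefore
$$\chi(\ox)=\binom{g-1}{n}.$$
For $n=1$ and for $n=g-2$ this equals $g-1$. Thus the inequality
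$\chi(\ox)\ge m(A)$ is attained in codimension $2$ for every $g\ge3$. In
particular, no lower bound for $\chi(\ox)$ in terms of $g$ alone can grow
faster than linearly.}
\end{ex}

\begin{ex}
{\rm Let $\Theta$ be the theta divisor of a very general principally polarized
abelian variety of dimension $g\ge2$. Then $\Theta$ is smooth, the abelian
variety is simple, and $\chi(\omega_\Theta)=1$. So the Theorem fails for
$g=n+1$.

Now let $\Theta_1\subset A_1$ and $\Theta_2\subset A_2$ be two such divisors,
with $\dim A_i\ge3$. The variety $X=\Theta_1\times\Theta_2$ has codimension
$2$ in its Albanese variety $A_1\times A_2$, which is not exceptional. It
satisfies $\chi(\ox)=1$, and $q(X)$ can be as large as we like. The two
projections are irregular fibrations.}
\end{ex}

\end{document}
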